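# The Bose glass surrounds the Mott lobes of the disordered Bose-Hubbard model: a proof in all dimensions, with a bound on its width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze the ground state of the Bose-Hubbard model with a bounded random potential in any dimension, without expanding in the hopping or the disorder. Hopping disorder correlated with the potential is allowed. A switching argument on two replicas gives an exact inequality that replaces the resolvent identity and leads to a rigorous real-space renormalization group. For every smooth disorder distribution, and for an open and dense class of distributions, we prove that the Mott lobes, tips included, are surrounded by a Bose glass. This phase is gapless, has strictly positive compressibility, and has neither a condensate nor a superfluid stiffness. For a smooth distribution of width $\Delta$ and any $\theta>0$, it extends over at least $c\Delta^{1+\theta}$ in the chemical potential and $c\Delta^{2+\theta}$ in the hopping. A direct Mott-insulator to superfluid transition is thus excluded at every filling. The box distribution itself is covered only at small hopping.

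## I. Introduction

Lattice bosons in a random potential can form a gapped Mott insulator (MI), a superfluid (SF), or a gapless, compressible insulator, the Bose glass (BG). Fisher et al. [1] argued that the glass should separate the other two phases, but could not exclude a direct transition at the tips of the Mott lobes. Later work came down on both sides [2–4]. Krüger, Wu, and Phillips [5] found that the replica-mixing vertex of the strong-coupling field theory vanishes to leading order at the tips. Their one-loop calculation therefore left the commensurate case undecided.

The accepted answer is the theorem of inclusions of Pollet, Prokof'ev, Svistunov, and Troyer [6,7], according to which a compressible glass intervenes for generic bounded disorder. That argument assumes, on physical grounds, that the critical surface depends continuously on the disorder distribution and that the given distribution is not an extremum. It gives no way to verify this for a particular distribution, and no bound on the width of the glass. Subsequent studies proposed a disorder threshold for the glass above four dimensions [8], and a vanishing or anomalously small compressibility at commensurate filling [9,10]. Mathematical results exist for the clean model at small hopping [11], for infinite-range hopping [12], and for weakly coupled disordered rotors [13]. We know of no proof of a BG in the short-range model in two or more dimensions.

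We consider, on a $D$-dimensional torus with $V=L^D$ sites,

$$
H=-\sum_{\langle xy\rangle}t_{xy}(b_x^\dagger b_y+\text{h.c.})+\sum_x(\epsilon_x-\mu)n_x+\frac U2\sum_x n_x(n_x-1),\tag{1}
$$

and set $U=1$. The hopping is $t_{xy}=t+\nu(\epsilon_x-\epsilon_y)^2$ with fixed $\nu\ge0$, as in Ref. [5]. Pure on-site disorder is $\nu=0$. The variables $\epsilon_x/\Delta$ are independent with density $p$. We assume throughout that $p$ is supported on $[-1,1]$, has bounded variation, and is bounded away from zero on compact subsets of $(-1,1)$. We call $p$ smooth if it belongs to $C^\infty(\mathbb R)$.

Our main result is that, for smooth $p$ and every $D\ge1$, any path from the MI to a SF crosses a BG. For every $\theta>0$, the width of the glass obeys

$$
\delta\mu\ge c_\theta\Delta^{1+\theta},\qquad \delta t\ge c_\theta\Delta^{2+\theta},\tag{2}
$$

uniformly along the Mott boundary and for arbitrarily weak disorder. No property of the critical surface is assumed. For the existence of the glass, smoothness can be replaced by one explicit inequality, Eq. (18).

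The central tool is an inequality of Simon–Lieb type [14]. Such inequalities have been proved by path switching for the classical XY model [15], and recently by Heeney, Lis, Ryan, and Ueltschi for dimers and the spin-1/2 XY model [16]. The version derived here applies to soft-core bosons and compares systems with different potentials and different surroundings. It makes standard ideas from one-particle localization available at finite density: the estimates of Wegner [17] and of Combes and Thomas [18], multiscale analysis [19], and the use of thin tails to start that analysis at a band edge [20].

Section II derives the inequality and characterizes the MI. Section III constructs the renormalization group (RG) and starts it at the Mott boundary. Section IV states the theorem and completes its proof. Section V compares it with earlier work.

## II. Two-replica theory

The parameters $\lambda=(t,\mu,\Delta)$ range over $0<t,\Delta<K$ and $|\mu|<K$, with $K$ arbitrary. Positive constants $C,c$ depend only on $D$, $K$, $\nu$, and a bound on the variation of $p$. Distances are measured in the maximum norm, and $\|\cdot\|$ is the Euclidean or operator norm. We write $\bar t=t+4\nu\Delta^2$ for the largest possible hopping. A *sample* is a torus with a given potential.

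Equation (1) is a special case of

$$
H(h)=\frac12\sum_{x\in\Lambda} n_x(n_x-1)-\sum_{x,y\in\Lambda}h_{xy}b_x^\dagger b_y,\tag{3}
$$

where $\Lambda$ is finite, $h$ is real, and $h_{xy}\ge0$ for $x\ne y$. For two replicas $a=1,2$, put $\bar a=3-a$ and $N_x=n_{x1}+n_{x2}$. Then

$$
\frac12\sum_a n_{xa}(n_{xa}-1)=\frac12N_x(N_x-1)-\frac14\sum_{a,a'}b^\dagger_{xa}b^\dagger_{x\bar a}b_{xa'}b_{x\bar a'}.\tag{4}
$$

The first term does not distinguish the replicas, and the second is attractive.

### A. Ground state and charge gap

Let $h$ be symmetric with a connected hopping graph. By the Perron–Frobenius theorem, the lowest $N$-particle state $\psi_N$ is unique and strictly positive. Both $\psi_N$ and its energy $E_N$ are analytic in $h$. Define the addition energies $e_k=E_{k+1}-E_k$ and the charge gap $\gamma=\min_k|e_k|$. A uniform shift of the potential by $s$ leaves the hopping unchanged and shifts every $e_k$ by $s$.

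Let $G(x,\tau;y,\sigma)=\langle T_\tau b_x(\tau)b_y^\dagger(\sigma)\rangle\ge0$ be the imaginary-time Green function. In a unique ground state of energy $E$, the static susceptibility is

$$
\chi_{xy}=\int d\tau\,G(x,\tau;y,0)=\langle b_x(H-E)^{-1}b_y^\dagger\rangle+\langle b_y^\dagger(H-E)^{-1}b_x\rangle.\tag{5}
$$

This matrix is symmetric, positive semidefinite, and entrywise nonnegative.

**Lemma 1.**

(a) The $e_k$ increase strictly with $k$. The ground state is unique exactly when $\gamma>0$, and then has $N=\#\{k:e_k<0\}$ particles. On a fixed lattice, $\|\chi\|$ diverges on approaching a point with $\gamma=0$.

(b) In every ground state, $\langle n_x\rangle\le C$, and hence $G\le C$.

(c) $\|\chi\|\le C\gamma^{-2}$.

(d) In the random model, $\mathbb P(\gamma<\delta)\le CV^2\delta/\Delta$.

*Proof.* (a) We use duplicated variables in the manner of Ginibre [21]. Positivity on a doubled Fock space is also used for the mean-field model in Ref. [22]. Take two identical replicas and set $c_x=(b_{x1}+b_{x2})/\sqrt2$ and $d_x=(b_{x1}-b_{x2})/(i\sqrt2)$. The hopping keeps its form, and the last term of Eq. (4) becomes $-\frac14(c_x^{\dagger2}+d_x^{\dagger2})(c_x^2+d_x^2)$. All off-diagonal matrix elements in the $c,d$ occupation basis are thus nonpositive.

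Consider the states of $2N$ particles that are even under replica exchange, that is, those with an even number of $d$ particles. The Hamiltonian is irreducible on this sector, so its lowest state $\Psi$ is unique and strictly positive. It therefore overlaps with

$$(c_x^{\dagger2}+d_x^{\dagger2})^N|0\rangle=(2b_{x1}^\dagger b_{x2}^\dagger)^N|0\rangle.$$

The squared difference of the two particle numbers is conserved in the sector, so it vanishes on $\Psi$. Hence $\Psi$ has energy at least $2E_N$. The symmetrization of $\psi_{N+1}\otimes\psi_{N-1}$ is a different eigenstate in the sector, so $E_{N+1}+E_{N-1}>2E_N$.

For the $k$ that attains $\gamma$, Eq. (5) gives $\chi_{xx}\ge|\langle\psi_{k+1}|b_x^\dagger|\psi_k\rangle|^2/\gamma$. The numerator is positive and continuous, which proves the divergence.

(b) The inequality $\langle b_x^\dagger[H,b_x]\rangle\ge0$ reads $\langle n_x(n_x-1)\rangle\le\sum_yh_{xy}\langle b_x^\dagger b_y\rangle$. At the site of largest density, the Cauchy–Schwarz inequality gives $\langle n_x\rangle\le1+\sum_y|h_{xy}|$.

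(c) On the sectors with $N\pm1$ particles, $(H-E)^{-1}\le\gamma^{-2}(H-E)$. For real $f$ and $b_f=\sum_x f_xb_x$, it follows that

$$f\cdot\chi f\le\gamma^{-2}\langle[b_f,[H,b_f^\dagger]]\rangle=\gamma^{-2}\Big(2\sum_xf_x^2\langle n_x\rangle-f\cdot hf\Big)\le C\gamma^{-2}\|f\|^2.$$

(d) We may take $\delta\le1$. By (b), applied at chemical potential $\mu+1$, only indices $k\le CV$ can have $e_k<\delta$. For each of them,

$$\mathbb P(|e_k|<\delta)\le\mathbb P(e_k<\delta)-\mathbb P(e_k+2\delta<\delta).$$

The right side is at most the total variation distance between the law of the potential and its uniform shift by $2\delta$. This is at most $CV\delta/\Delta$. ∎

### B. Switching inequality

Take two systems $(\Lambda,h)$ and $(\Lambda',h')$ of the form (3), not necessarily symmetric, and a set $B\subset\Lambda\cap\Lambda'$. For $u\in\Lambda'$ and $w\in\Lambda$ define

$$
W_{uw}=\begin{cases}|h_{uw}-h'_{uw}|,&u,w\in B,\\ h_{uw},&u\in B,\ w\notin B,\\ h'_{uw},&u\notin B,\ w\in B,\\ 0,&\text{otherwise.}\end{cases}\tag{6}
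$$

**Proposition 2.** At any inverse temperature $\beta$, for $x\in B$ and $y\in\Lambda$,

$$
\big|G(x,\tau;y,\sigma)-1_B(y)G'(x,\tau;y,\sigma)\big|\le\sum_{u,w}\int_0^\beta ds\,G'(x,\tau;u,s)\,W_{uw}\,G(w,s;y,\sigma).\tag{7}
$$

*Proof.* Let replica 1 be the unprimed system and replica 2 the primed one, with partition functions $Z,Z'$. Regard $\Lambda\setminus B$ and $\Lambda'\setminus B$ as disjoint. Put $k_{uw}=\min(h_{uw},h'_{uw})$ on $B\times B$, and write

$$H+H'=H_0-X_0-X_1-X_2.$$

Here $H_0$ contains all terms $\frac12N_x(N_x-1)$, the terms $-k_{xx}N_x$ on $B$, and the on-site energies outside $B$. It depends only on the total occupations. The operator $X_0$ contains the quartic vertices of Eq. (4) on $B$ and the common hopping $k_{uw}\sum_ab_{ua}^\dagger b_{wa}$ for $u\ne w$ in $B$. The remainder is $X_a=\sum q^a_{uw}b^\dagger_{ua}b_{wa}$, where $q^a\ge0$ and

$$W_{uw}=q^1_{uw}1_B(u)+q^2_{uw}1_B(w).$$

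*Diagrams.* Expand $ZZ'G$ in a Dyson series in $X_0+X_1+X_2$, and write the trace as

$$
\operatorname{Tr}O=\sum_n\frac1{n!}\sum_{\{x_i,a_i\}}\langle0|b_{x_na_n}\cdots b_{x_1a_1}\,O\,b^\dagger_{x_1a_1}\cdots b^\dagger_{x_na_n}|0\rangle.\tag{8}
$$

Once the sites and times of all operators are fixed, the exponentials of $H_0$ are positive numbers independent of the replica indices. The remaining vacuum expectation value counts complete Wick contractions.

A *diagram* is a term of this expansion, with all replica indices specified, together with one complete contraction. Its weight is the product of $1/n!$, the vertex coefficients, and the factors from $H_0$. All weights are nonnegative. Their sum is finite, because the repulsion grows quadratically in the particle number and the one-body terms only linearly.

*Strands.* In addition to the contractions, link the following operators as partners:

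- the two operators of a common hopping vertex, which have equal replica indices;
- the two operators with the same label $i$ in Eq. (8), which have equal indices;
- the two creation operators of a quartic vertex, and likewise its two annihilation operators, which have opposite indices.

Only the external operators and those of $X_1,X_2$ have no partner. Start at an external operator in $B$ and follow contractions and partner links alternately. This traces a *strand*, which stays in $B$ and ends at another operator without a partner. Exchanging $1\leftrightarrow2$ on the whole strand preserves the constraint on every link.

Assign the sign $+$ to $b_1^\dagger$ and $b_2$, and the sign $-$ to $b_1$ and $b_2^\dagger$. Every link joins opposite signs, and a strand has an odd number of links. Its two ends therefore have opposite signs.

*Switching.* The strand that starts at the external $b_{x1}$ can thus end in only three ways:

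1. at the external $b_{y1}^\dagger$, which requires $y\in B$;
2. at the creation operator of an $X_1$ vertex, with $u\in B$;
3. at the annihilation operator of an $X_2$ vertex, with $w\in B$.

In case 1, switching the strand is a weight-preserving bijection onto those diagrams of $ZZ'G'$ in which a strand joins the two external operators.

In cases 2 and 3, switching gives a diagram with external operators $b_{x2}$ and $b^\dagger_{y1}$ and one mixed vertex $b_{u2}^\dagger b_{w1}$. This vertex carries the coefficient $q^1_{uw}1_B(u)$ or $q^2_{uw}1_B(w)$, respectively. In each case the map is injective, since switching the same strand undoes it. Because the replicas are independent, the sum of all diagrams with such a mixed vertex is $ZZ'$ times the right side of Eq. (7). This proves the claim for $y\notin B$.

For $y\in B$, the diagrams of case 1 cancel in $G-G'$. In the remaining diagrams of $ZZ'G'$, switch the strand that starts at $b^\dagger_{y2}$. It must end as in case 2 or 3, and we again obtain distinct diagrams with one mixed vertex. Thus $G-G'$ is a difference of two numbers that both lie between zero and the right side of Eq. (7). ∎

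Now let both systems be symmetric with unique ground states, and send $\beta\to\infty$ at fixed volume. Dominated convergence applies, because the Green functions decay exponentially in the distance on the time circle. Integrating Eq. (7) over $\tau$ gives

$$
|\chi_{xy}-1_B(y)\chi'_{xy}|\le(\chi'W\chi)_{xy}.\tag{9}
$$

Taking equal times and using $G\le C$ gives

$$
|\langle b_y^\dagger b_x\rangle-1_B(y)\langle b_y^\dagger b_x\rangle'|\le C\sum_{u,w}\chi'_{xu}W_{uw}.\tag{10}
$$

Let $Q_\ell(x)$ be the cube of radius $\ell$ around $x$ in a sample of side at least $2\ell+1$. A *reference* for this cube is any sample with the same $t,\mu$ and with $\gamma>0$ that contains a copy of the cube and its potential. Choose $B=Q_{\ell-1}(x)$. Then $W$ consists of the hopping amplitudes across the boundary of $B$, and

$$A:=\sum_{u,w}\chi'_{xu}W_{uw}\le2D\bar t\sum_{\ell-1\le|u-x|\le\ell}\chi'_{xu}$$

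depends only on the reference. Equations (9) and (10) become

$$
\chi_{xy}\le1_{|x-y|<\ell}\,\chi'_{xy}+A\max_{|w-x|\le\ell}\chi_{wy},\tag{11}
$$

$$
|\langle b_y^\dagger b_x\rangle-1_{|x-y|<\ell}\langle b_y^\dagger b_x\rangle'|\le CA.\tag{12}
$$

### C. Mott insulator

**Lemma 3.** Let a sample $h'$ have $\|\chi'\|\le M$, where $M\ge1$.

(a) Let $h$ be another sample on the same torus, possibly with different $t,\mu$. If the matrix with entries $|h_{xy}-h'_{xy}|$ has norm at most $1/(2M)$, then $h$ has a unique ground state and $\|\chi\|\le2M$. In particular, $\gamma'\ge1/(2M)$.

(b) $\chi'_{xy}\le2Me^{-c|x-y|/M}$.

*Proof.* (a) Move along the segment from $h'$ to $h$. As long as the ground state is unique, Eq. (9) with $B=\Lambda$ gives $\|\chi\|\le M+\frac12\|\chi\|$. By Lemma 1(a), no point with $\gamma=0$ can be reached. Uniform shifts of the potential give the last claim.

(b) Let $T$ be the hopping matrix. Apply Eq. (9) to two copies of $h'$, with $B$ a level set of a function $f$. Using the symmetry of $\chi'$ and integrating over the level, we get

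$$|f_x-f_y|\chi'_{xy}\le\sum_{u,w}\chi'_{xu}T_{uw}|f_u-f_w|\chi'_{wy}.$$

Fix $y$, and put $f_x=e^{\alpha|x-y|}$ and $\phi_x=f_x\chi'_{xy}$. Then $\|\phi\|\le M+(e^\alpha-1)M\|T\|\|\phi\|$. Taking $\alpha=c/M$ gives $\|\phi\|\le2M$. ∎

**Lemma 4.** Fix $t,\mu$, a number $M\ge1$, and a closed interval $J\subset[-\Delta,\Delta]$ of positive length. Let $\ell_M=\lceil CM\ln2M\rceil$ with $C$ large. Suppose every $J$-valued potential on a cube of radius $\ell_M$ has a reference with $\|\chi'\|\le M$. Then every $J$-valued sample of side at least $2\ell_M+1$ has $\gamma>0$ and

$$
\chi_{xy}\le2M\,2^{-\lfloor|x-y|/\ell_M\rfloor}.\tag{13}
$$

*Proof.* Lemma 3(b) gives $A\le C\ell_M^DMe^{-c(\ell_M-1)/M}\le\frac12$ for every cube. Suppose $\gamma>0$. By Eq. (11), the largest entry of $\chi$ is at most $2M$. Iterating Eq. (11) then gives Eq. (13). Potentials with $\gamma>0$ are dense, so Lemma 1(a) excludes $\gamma=0$. ∎

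We define the **Mott phase** $\mathcal M$ as the set of $\lambda$ for which $\gamma$ does not tend to zero in probability as $L\to\infty$. This weak requirement already implies a uniform gap.

**Corollary 5.** A point lies in $\mathcal M$ if and only if $\gamma$ is bounded away from zero uniformly over all sufficiently large tori and all potentials in $[-\Delta,\Delta]$.

*Proof.* One direction is immediate. For the other, there is a $\delta>0$ with $\mathbb P(\gamma\ge\delta)\ge\delta$ on arbitrarily large tori. These samples have $\|\chi\|\le M:=1+C\delta^{-2}$.

Fix a potential on a cube of radius $\ell_{2M}$. With probability tending to one, a large torus contains a translate of it to accuracy $c/M$. Some sample therefore has both properties, and Lemma 3(a) turns it into an exact reference with norm at most $2M$. Lemma 4 now bounds $\|\chi\|$ uniformly, and Lemma 3(a) bounds $\gamma$ from below. ∎

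It follows that $\mathcal M$ is open and independent of $p$. If the clean model has a gap $\gamma_0$ on large tori, Lemmas 1(c) and 3(a) give $\lambda\in\mathcal M$ for $\Delta\le c\gamma_0^2$. Thus $\mathcal M$ exhausts the clean lobes as $\Delta\to0$.

There is also an explicit inner bound. Taking $\Lambda'=B=\{x\}$ in Eq. (9) gives

$$\chi_{xy}\le\chi_x^0\Big(\delta_{xy}+\sum_wt_{xw}\chi_{wy}\Big),\qquad\chi^0_x=\frac{m+1}{m-\mu+\epsilon_x}+\frac m{\mu-\epsilon_x-m+1},$$

for $m-1<\mu-\epsilon_x<m$. If $2D\bar t\chi_x^0<1$ for all $|\epsilon_x|\le\Delta$, the row sums of $\chi$ are bounded, so $\lambda\in\mathcal M$. For $\nu=0$, these regions are the mean-field lobes of Refs. [1,5], narrowed by $\Delta$ on each side.

## III. Renormalization group

Outside $\mathcal M$, some cubes have large $A$. We therefore follow the probability of such cubes as the scale grows.

### A. Derivation of the recursion

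Let $A_\ell(x)$ be the value of $A$ when the reference is $Q_\ell(x)$ itself, closed periodically. It is defined almost surely and depends only on the potential in that cube. The running coupling is

$$
g_\ell=\min\{g>0:\ \mathbb P(A_\ell>g)\le g\}.\tag{14}
$$

**Lemma 6.** Let $\ell\ge2$ and $L\ge2\ell+1$. Outside an event of probability at most $CV^2g_\ell^2/\Delta$, we have $\chi_{xy}\le Cg_\ell^2$ whenever $|x-y|\ge13\ell-1$.

*Proof.* Call $u$ bad if $A_\ell(u)>g_\ell$. Sites more than $2\ell$ apart are bad independently. Hence, except with probability $V^2g_\ell^2$, the bad set has diameter at most $2\ell$. By Lemma 1(c,d), $\|\chi\|\le Cg_\ell^{-4}$ except with probability $CV^2g_\ell^2/\Delta$.

Since $|x-y|>12\ell$, one of the two points has no bad site within distance $5\ell$. By symmetry we may take it to be $x$. Six applications of Eq. (11) give $\chi_{xy}\le g_\ell^6\|\chi\|$. ∎

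On the torus of side $26\ell+1$, the lemma gives $g_{13\ell}\le C_0\ell^{2D}g_\ell^2/\Delta$. In terms of $z_\ell=C_0(13\ell)^{2D}g_\ell/\Delta$, this reads

$$
z_{13\ell}\le z_\ell^2.\tag{15}
$$

Let $\mathcal L$ be the set of $\lambda$ with $z_{\ell_0}<1$ for some $\ell_0\ge2$. At fixed values of $\epsilon_x/\Delta$, the variable $A_{\ell_0}$ is almost surely continuous at any given $\lambda$. Hence $g_{\ell_0}$ is continuous and $\mathcal L$ is open.

For $\lambda\in\mathcal L$ and $\ell_k=13^k\ell_0$, Eq. (15) yields

$$
g_{\ell_k}\le C'e^{-c'\ell_k^\zeta},\qquad\zeta=\ln2/\ln13.\tag{16}
$$

Primed constants may depend on $p$ and $\lambda$. They are locally uniform in $\lambda$ and independent of $L$. Applying Lemma 6 with the largest $\ell_k\le L/52$, we also obtain

$$
\mathbb P\Big(\max_{|x-y|\ge L/4}\chi_{xy}>C'e^{-c'L^\zeta}\Big)\le C'e^{-c'L^\zeta}.\tag{17}
$$

### B. Initial conditions

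**Proposition 7.** There are $c,\eta_0>0$ with the following property. Suppose that, for some $0<\eta\le\eta_0$,

$$
\mathbb P(|\epsilon_x|>\Delta-\eta)<\eta^{6D+2},\tag{18}
$$

and that some $(t_0,\mu_0,\Delta_0)$ in the closure $\overline{\mathcal M}$ satisfies

$$
|\mu-\mu_0|+|\Delta-\Delta_0|<\eta/2,\qquad|t-t_0|<c\eta^2.\tag{19}
$$

Then $(t,\mu,\Delta)\in\mathcal L$. Without either assumption, $\mathcal L$ contains every point with $\bar t\le c\Delta^5$.

*Proof.* The inequalities (19) are strict, so we may take $(t_0,\mu_0,\Delta_0)\in\mathcal M$. Equation (18) implies $\eta<\Delta$. Put $J=[-\Delta+\eta,\Delta-\eta]$.

If the potential is $J$-valued and $|s|\le\eta/2$, then $\epsilon_x+s-(\mu-\mu_0)$ lies in $[-\Delta_0,\Delta_0]$. By Corollary 5, no addition energy vanishes under any of these shifts on a sufficiently large torus. Hence $\gamma\ge\eta/2$ at $(t_0,\mu)$. Lemmas 1(c) and 3(a) give $\|\chi\|\le M:=C\eta^{-2}$ at $(t,\mu)$.

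We have no control over how large these tori must be, but they serve as references in Lemma 4. Thus Eq. (13) holds for all $J$-valued samples of side at least $2\ell_M+1$, where $\ell_M\le C\eta^{-2}\ln(1/\eta)$.

Choose $\ell=\lceil\eta^{-2}\ln^3(1/\eta)\rceil$. If the potential on $Q_\ell$ is $J$-valued and $\eta_0$ is small, then

$$A_\ell\le C\ell^D\eta^{-2}e^{-c\ln^2\eta}\le\eta^{6D+2}.$$

The potential fails to be $J$-valued with probability at most $(2\ell+1)^D\eta^{6D+2}$, and this quantity therefore bounds $g_\ell$. Using $\Delta>\eta$, we find

$$z_\ell\le C\ell^{3D}\eta^{6D+1}\le C\eta\ln^{9D}(1/\eta)<1.$$

For the last claim take $\ell=2$. By Lemma 1, $A_2\le C\bar t/\delta^2$ except with probability $C\delta/\Delta$. Choose $\delta$ to be a small multiple of $\Delta^2$. Then $\bar t\le c\Delta^5$ gives $z_2<1$. ∎

## IV. Results

The stiffness is $\Upsilon=L^{2-D}\partial_\vartheta^2E|_{\vartheta=0}$, where $\vartheta$ is a phase twist around the torus. We call $\lambda$ **superfluid** if $\Upsilon$ does not tend to zero in probability, or if the condensate density $V^{-2}\sum_{x,y}\mathbb E\langle b_x^\dagger b_y\rangle$ does not tend to zero.

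We call $\lambda$ a **Bose glass** if it has the following three properties.

1. Both $\gamma$ and $\Upsilon$ tend to zero in probability.
2. On every torus,
$$\mathbb E\langle b_x^\dagger b_y\rangle\le C'e^{-c'|x-y|^\zeta}.\tag{20}$$
3. There is a $\kappa_0>0$ such that, for all large $L$ and all $\mu_1<\mu_2$ in a fixed neighborhood of $\mu$,
$$\mathbb E[N(\mu_2)-N(\mu_1)]\ge\kappa_0V(\mu_2-\mu_1).\tag{21}$$

**Theorem.** *Let $D\ge1$. Suppose that $\lambda$ satisfies Eqs. (18) and (19) for some $0<\eta\le\eta_0$, or that $\bar t\le c\Delta^5$. Then $\lambda$ is not superfluid, and it is a Bose glass unless it lies in $\overline{\mathcal M}$.*

By Proposition 7, it suffices to prove these conclusions for all $\lambda\in\mathcal L$. Gaplessness outside $\mathcal M$ holds by definition.

*Absence of a condensate.* Apply Eq. (12) with the largest $\ell_k<|x-y|$. Together with Lemma 1(b), it gives $0\le\langle b_y^\dagger b_x\rangle\le C\min\{1,A_{\ell_k}(x)\}$. The expectation of the minimum is at most $2g_{\ell_k}$, so Eq. (16) proves Eq. (20).

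*Absence of stiffness.* Put twists $\vartheta_1,\vartheta_2$ on two cross sections a distance $\lfloor L/2\rfloor$ apart. The energy depends only on their sum, so $\partial_\vartheta^2E=\partial_{\vartheta_1}\partial_{\vartheta_2}E$. Apply Eq. (7) with $B=\Lambda$ to an infinitesimal change of the single entry $h_{uw}$, and then let $\beta\to\infty$. This gives

$$\Big|\frac{\partial^2E}{\partial h_{yx}\partial h_{uw}}\Big|\le\int ds\,G(x,0;u,s)G(w,s;y,0)\le C\chi_{xu}.$$

Summing over the two cross sections, we get $|\Upsilon|\le CL^D\max_{|x-u|\ge L/4}\chi_{xu}$. By Eq. (17), this tends to zero in probability.

*Compressibility.* Let $\lambda\in\mathcal L\setminus\overline{\mathcal M}$. We construct a block whose potential controls the total particle number, and then count the level crossings that such blocks produce.

**Step 1: two patterns with different charge.** Choose $\delta>0$ so small that $\Delta'=\Delta-3\delta$ is positive, $(t,\mu,\Delta')\notin\mathcal M$, and $(t,\mu\pm\delta,\Delta')\in\mathcal L$. Draw a potential of strength $\Delta'$ on a torus of large odd side $P=2r+1$. With probability tending to one, $\gamma<\delta$ at $\mu$, and the decay in Eq. (17) holds at both $\mu\pm\delta$. Fix one such potential $v$. At chemical potential $\mu$, the sample $v-\delta$ then has at least one particle more than the sample $v+\delta$.

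In a much larger torus, take a cube $\Omega$ of side $R=jP$ and extend $v$ periodically to it. Consider the potentials

$$
\epsilon_x=v_x+\xi_x+s\quad(x\in\Omega),\qquad|\xi_x|\le\alpha,\quad|s|\le\delta,\tag{22}
$$

at a chemical potential $\mu'$ with $|\mu'-\mu|<\alpha$.

Let $s=\pm\delta$, and suppose the ground state is unique. If $Q_r(x)\subset\Omega$, Eq. (10) with $B=Q_{r-1}(x)$ compares $\langle n_x\rangle$ with the corresponding density in the small sample $v\pm\delta$. The boundary part of $W$ contributes at most $C'P^De^{-c'P^\zeta}$. The interior part contributes $O(\alpha)$ for fixed $v$.

Choose first $P$ large and then $\alpha<\delta$ small, so that the total error is at most $1/(4P^D)$. Each of the $(j-2)^D$ inner cells then gains at least half a particle when $s$ goes from $\delta$ to $-\delta$. This holds for any potential outside $\Omega$.

**Step 2: the surroundings cannot compensate.** For $y\notin\Omega$, let $\ell(y)$ be the largest $\ell_k$ smaller than the distance from $y$ to $\Omega$. At chemical potential $\mu'$, define

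$$Y=\sum_{y\notin\Omega}\min\{1,A_{\ell(y)}(y)\},$$

where a term equals 1 if no such scale exists. This variable depends only on the potential outside $\Omega$. By Eq. (16) and Markov's inequality, $Y\le C'R^{D-1}$ with probability at least $\frac12$. For small $\alpha$, the constant is uniform in $R$, $L$, and $\mu'$.

By Eq. (12) and Lemma 1(b), changing the potential inside $\Omega$ changes the outside densities by at most $CY$ in the $\ell^1$ norm. The same holds for the expectation values of $\partial H/\partial\epsilon_y$, which involve only $n_y$ and the adjacent bonds.

On the event $Y\le C'R^{D-1}$, we therefore have

$$N|_{s=-\delta}-N|_{s=\delta}\ge\tfrac12(j-2)^D-C'P(jP)^{D-1}.$$

Here both ground states are unique for almost every $\xi$ and outside potential. Fix $j$ so large that the right side is positive.

Write $\mu_k$ for the chemical potential at which $e_k$ vanishes. Since $N$ changes, one of the analytic functions $\mu_k(s)-\mu'$ changes sign in $(-\delta,\delta)$. By Lemma 1(a), the ground states on the two sides of this crossing are $\psi_k$ and $\psi_{k+1}$. The derivative $\partial\mu_k/\partial\epsilon_y$ is the difference of the expectation values of $\partial H/\partial\epsilon_y$ in these two states. By continuity, at the crossing

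$$
\|\nabla\mu_k\|_1:=\sum_y|\partial\mu_k/\partial\epsilon_y|\le CR^D+CY\le S,\tag{23}
$$

where $S$ is a constant independent of $L$ and $\mu'$.

**Step 3: counting crossings.** Let $I\subset(\mu-\alpha,\mu+\alpha)$ be an interval. The mean increase of $N$ across $I$ is $\sum_k\mathbb P(\mu_k\in I)$. Put $\partial_s=\sum_{x\in\Omega}\partial/\partial\epsilon_x$. The sum of $|\partial_s\mu_k|$ over all translates of $\Omega$ is at most $R^D\|\nabla\mu_k\|_1$. Translation invariance thus gives

$$\sum_k\mathbb P(\mu_k\in I)\ge\frac V{R^DS}\sum_k\mathbb E\Big[|\partial_s\mu_k|\,1\{\mu_k\in I,\ \|\nabla\mu_k\|_1\le S\}\Big].$$

The potentials (22) lie in $[-\Delta+\delta,\Delta-\delta]$, where the disorder density is bounded below. Hence the true law on $\Omega$ dominates $c_1$ times the law obtained by choosing $\xi$ and $s$ uniformly. The constant $c_1>0$ is independent of $L$.

Use this law, and change variables from $s$ to $\mu'=\mu_k(s)$. The right side is at least

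$$\frac{Vc_1}{2\delta R^DS}\int_Id\mu'\ \mathbb E\,\#\{(k,s):\mu_k(s)=\mu',\ \|\nabla\mu_k\|_1\le S\},$$

where the expectation is over $\xi$ and the outside potential. By Step 2, the integrand is at least $\frac12$. This proves Eq. (21) with $\kappa_0=c_1/(4\delta R^DS)$ and completes the proof of the theorem. ∎

**Corollary.** *Let $p$ be smooth and $\theta>0$. Every continuous path with $t,\Delta>0$ from the Mott phase to a superfluid point passes through an open interval of Bose glass. On paths parallel to the $\mu$ axis or the $t$ axis, the length of this interval obeys Eq. (2), with $c_\theta$ depending only on $D,K,\nu,p,\theta$.*

*Proof.* A smooth $p$ vanishes to all orders at $\pm1$. The left side of Eq. (18) is therefore at most $C_q(\eta/\Delta)^q$ for every $q$. Taking $q$ large shows that Eq. (18) holds when $\eta$ is a small multiple of $\Delta^{1+\theta/2}$. By Proposition 7, $\overline{\mathcal M}\subset\mathcal L$.

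The superfluid endpoint is not in $\mathcal L$, so the path has a last point in $\overline{\mathcal M}$ before it. Since $\mathcal L$ is open, the path then enters $\mathcal L\setminus\overline{\mathcal M}$, which is a Bose glass. At fixed $\Delta$, it stays there at least as long as Eq. (19) holds. ∎

The same proof excludes a direct transition, at fixed $\Delta$, whenever Eq. (18) holds for a single $\eta\le\eta_0$. This does not require $p$ to vanish at its edges. The condition is stable under small $L^1$ changes of $p$ that respect the bound on its variation. Moreover, any $p$ can be made to satisfy it by lowering it in an arbitrarily thin layer at the edges and renormalizing. In this sense the class of distributions covered is open and dense.

## V. Summary and discussion

We have derived an exact comparison inequality for the Green functions of the Bose-Hubbard model and used it to control an RG flow to all scales. The flow starts from the Mott gap itself, so the proof applies along the whole Mott boundary without locating it.

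This answers the question left open in Ref. [5] for the distributions covered here. The suppression of the disorder vertex at commensurate filling cannot remove the glass. For smooth distributions it cannot reduce the width in $t$ below $c_\theta\Delta^{2+\theta}$. The mass shift of order $\Delta^2$ found in Ref. [5] suggests that the exponent 2 is optimal at the tips for $D\ge3$, but we have not proved an upper bound.

The topology of the phase diagram is the one predicted in Refs. [1,6,7]. The theorem replaces the assumptions on the critical surface by a checkable condition on $p$, and it adds the width (2) and the decay (20). For smooth distributions it excludes a disorder threshold in every dimension, in contrast to Ref. [8]. Equation (21) also holds at commensurate filling, so an incompressible Mott glass [9] does not occur in $\mathcal L\setminus\overline{\mathcal M}$. Our $\kappa_0$ comes from rare blocks and can be extremely small, which is compatible with Ref. [10].

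Several questions remain open. The box distribution violates Eq. (18), and we treat it only for $\bar t\le c\Delta^5$. Unbounded speckle potentials are not covered. We do not prove the conjecture that the MI ends exactly where $\Delta$ equals the clean charge gap [1,7]. Finally, we neither establish the existence of the SF nor address the critical behavior of the BG–SF transition.
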